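\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=23mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\dd{\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Arbitrary eddy viscosity by vanishing Lie transport noises}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-30pt}

\begin{abstract}
We study the 3D Navier--Stokes equations with a fixed viscosity and a
Stratonovich noise that both transports and stretches the vorticity. We show
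that $1/2$ is the exact H\"older exponent up to which a vanishing noise can
change the dynamics. If the noises tend to zero in $C^\theta$ with
$\theta>1/2$, the solutions converge to those of the unperturbed equations. In
contrast, there are smooth noises tending to zero in $C^{1/2}$ for which the
limit is the Navier--Stokes system with any prescribed viscosity, larger or
smaller than the original one, or even the Euler system. Moreover, for any
$H^2$-ball of initial velocities, a smooth noise of arbitrarily small
$C^{1/2}$-norm gives global strong solutions with high probability.
\end{abstract}

\section{Introduction}

We study the 3D Navier--Stokes equations on $\T^3=\R^3/(2\pi\Z)^3$ with Lie
transport noise:
\begin{equation}\label{SNS}
\dd\omega+(u\cdot\nabla\omega-\omega\cdot\nabla u)\,\dd t
+\sum_k(\sigma_k\cdot\nabla\omega-\omega\cdot\nabla\sigma_k)\circ\dd W^k_t
=\nu\Delta\omega\,\dd t .
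\end{equation}
Here $\nu>0$ is fixed, $\omega$ is the vorticity and
$u=\curl(-\Delta)^{-1}\omega$ is the velocity. The $W^k$ are independent real
Brownian motions, and $\sigma=(\sigma_k)_k$ is a finite family of smooth,
time-independent, divergence free vector fields. We ask which deterministic
equations can be reached from \eqref{SNS} when the noise tends to zero. The
answer depends on the norm in which this happens. In $C^\theta$ with
$\theta>1/2$, nothing survives of the noise. In $C^{1/2}$, one can reach
\begin{equation}\label{NS}
\partial_t\bar\omega+\bar u\cdot\nabla\bar\omega-\bar\omega\cdot\nabla\bar u
=\bar\nu\Delta\bar\omega
\end{equation}
for every $\bar\nu\ge0$. Thus the eddy viscosity $\bar\nu-\nu$ can take any
value in $[-\nu,\infty)$.

\subsection{Motivations}

The noise in \eqref{SNS} was introduced by Holm \cite{Holm} to represent
unresolved motions in a way compatible with Kelvin's circulation theorem. It
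acts on the vorticity exactly as the resolved velocity does, so it includes
vortex stretching.

For scalar equations the effect of small-scale transport noise is well
understood. Galeati \cite{Gal} proved that, when the noise moves to high
frequencies at constant intensity, the martingale part disappears and the
It\^o--Stratonovich corrector remains as an additional Laplacian; see
\cite{FGL} for the 2D Euler equations. The extra diffusivity is nonnegative and
proportional to $\sum_k|\sigma_k|^2$. Flandoli and Luo \cite{FL} used this
mechanism to prevent blow-up of the 3D vorticity with high probability, for a
strong noise without the stretching term. Agresti treated transport noise
acting on the velocity, first with hyperviscosity \cite{Ag24} and then without
\cite{Ag26}. Jiao and Romito \cite{JR} removed the need for a large intensity
by replacing transport with a pseudo-differential operator.

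The stretching term is the known obstacle in this theory, see
\cite[Appendix 2]{FL}. The result closest to ours on regularity is due to
Agresti, Butori and Luongo \cite{ABL}. They prove global existence with high
probability for Lie transport noise of large intensity, after strengthening the
Laplacian by a logarithm. The result closest to ours on scaling limits is due
to Butori and Luongo \cite{BL}. For the linear induction equation with
homogeneous helical noise, they derive a mean-field equation containing the
$\alpha$-term of Steenbeck, Krause and R\"adler \cite{SKR}. Their
$\alpha$-tensor is constant and their eddy diffusivity is nonnegative. Both
papers point to negative eddy viscosity, known from multiscale expansions
\cite{DF,LNVW}, as a possible effect of stretching, but it does not occur in
their limit equations. These works leave three questions for \eqref{SNS}. Can
the noise produce a negative eddy viscosity? Can it prevent blow-up without
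hyperviscosity? How large must it be to have any effect?

We answer these questions by using stretching as the source of the eddy
viscosity. The argument has two stages. First, a helical noise of frequency $M$
and amplitude $M^{-1/2}$ generates any prescribed smooth diagonal tensor
$\alpha(x)$, while its direct contribution to the viscosity vanishes. Second, a
rapidly oscillating $\alpha$-tensor with zero mean changes the effective
viscosity. That fluctuations of $\alpha$ can lower the turbulent diffusivity is
an idea of Kraichnan \cite{Kr}, see also Moffatt \cite{Mof}. We choose tensors
for which two components of the vorticity are carried by shear flows, with real
or imaginary velocities. Taylor's dispersion formula \cite{Tay} then gives a
correction of either sign, and finitely many such steps reach any viscosity.
The steps are performed from coarse to fine scales, as in reiterated
homogenization \cite{BLP} and in the construction of Armstrong and Vicol
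\cite{AVi}.

The main difficulty lies in the second stage. The tensors have size $N$ at
frequency $N$, and the usual energy and enstrophy estimates are not uniform in
$N$. We use instead a norm made of the velocity and two components of the
vorticity. It yields a uniform estimate for the linear part, and it controls
the nonlinearity through product laws of the kind used for fluids with
anisotropic viscosity \cite{CDGG,Ift}.

Our notation is as follows. We write $H^s$ for the usual Sobolev spaces and
$\langle\cdot,\cdot\rangle$ for the $L^2$ pairing. The space $V^s$ consists of
the divergence free fields in $H^s$ with zero mean, with norm
$\|v\|_s=\|(-\Delta)^{s/2}v\|_{L^2}$. The orthogonal projection onto $V^0$ is
$\Pi$, and $P_m$ is the projection onto Fourier modes of length at most $m$. We
set $B(u,v)=-\Pi(u\cdot\nabla v)$ and
\[
\|v\|_{X_T}=\sup_{t\le T}\|v(t)\|_1+\Big(\int_0^T\|v(t)\|_2^2\,\dd t\Big)^{1/2}.
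\]
The canonical basis of $\R^3$ is $e_1,e_2,e_3$, with indices taken modulo $3$.
Constants denoted by $C$ are allowed to vary between occurrences.

\subsection{Structure of noise}\label{subs-noise}

A \emph{noise} is a finite family $\sigma$ as in \eqref{SNS}. With $d$ the
distance on $\T^3$ and $\theta\in(0,1]$, we measure its size by
\[
\|\sigma\|_\infty^2=\sup_x\sum_k|\sigma_k(x)|^2,\qquad
\|\sigma\|_{C^\theta}^2=\|\sigma\|_\infty^2
+\sup_{x\ne y}\frac{\sum_k|\sigma_k(x)-\sigma_k(y)|^2}{d(x,y)^{2\theta}} .
\]
These quantities depend only on the covariance of $\sum_k\sigma_kW^k_t$. Put
\[
L_kv=\Pi(\sigma_k\times\curl v),\qquad S=\frac12\sum_kL_k^2 .
\]
Since $\curl(\sigma_k\times\omega)=\omega\cdot\nabla\sigma_k-\sigma_k\cdot\nabla\omega$,
the It\^o form of \eqref{SNS} for the velocity is
\begin{equation}\label{Ito}
\dd u=\big[\nu\Delta u+Su+B(u,u)\big]\dd t+\sum_kL_ku\,\dd W^k_t,\qquad u(0)=u_0 .
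\end{equation}
For all the noises in the statements below and every $u_0\in V^{1/2}$, equation
\eqref{Ito} has a unique maximal strong solution $(u,\tau)$, with paths in
$C([0,\tau);V^{1/2})\cap L^2_{\rm loc}([0,\tau);V^{3/2})$; see
Section~\ref{subs-stab}.

We now describe the noises that we use. Let
$\alpha=\diag(\alpha_1,\alpha_2,\alpha_3)$ be a smooth matrix field. Fix a
constant $a_0>\max_j\|\alpha_j\|_{L^\infty}$ and define
\[
a_{j,+}=\sqrt{a_0+\alpha_j},\qquad a_{j,-}=\sqrt{a_0},\qquad
h_{j,\pm}=e_{j+1}\mp\mathrm{i}e_{j+2}.
\]
For $n\ge1$ and $n<l\le2n$, set
\begin{equation}\label{helical}
\begin{aligned}
\Psi_{j,\pm,l}&=\mp n^{-1/2}2^{-3l/2}\curl\big(a_{j,\pm}\,
\mathrm{e}^{\mathrm{i}2^lx_j}h_{j,\pm}\big)
=(n2^l)^{-1/2}\mathrm{e}^{\mathrm{i}2^lx_j}\zeta_{j,\pm,l},\\
\zeta_{j,\pm,l}&=a_{j,\pm}h_{j,\pm}\mp2^{-l}\nabla a_{j,\pm}\times h_{j,\pm}.
\end{aligned}
\end{equation}
The \emph{helical noise} $\sigma^{\alpha,n}$ is the family of the $12n$ real
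and imaginary parts of these fields. They are divergence free, being curls. The
distribution over $n$ dyadic frequencies is what makes the noise small at the
endpoint exponent $1/2$.

\subsection{Main results}

We first state the results on vanishing noises, and then the result on global
existence.

\subsubsection{Scaling limits of vanishing noises}

Above the exponent $1/2$, a small noise is a small perturbation.

\begin{theorem}\label{thm-rigid}
Let $\theta\in(1/2,1]$, and let
$\bar u\in C([0,T];V^{1/2})\cap L^2(0,T;V^{3/2})$ solve \eqref{NS} with
$\bar\nu=\nu$. There are $\varepsilon_0,\delta_0,C>0$ such that, for every
noise with $\|\sigma\|_{C^\theta}\le\varepsilon_0$ and every
$\delta\in(0,\delta_0]$, the solution of \eqref{Ito} with $u_0=\bar u(0)$
satisfies
\[
\P\Big(\tau>T,\ \sup_{t\le T}\|u(t)-\bar u(t)\|_{1/2}<\delta\Big)
\ge1-C\delta^{-2}\|\sigma\|_{C^\theta}^2 .
\]
\end{theorem}

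At the exponent $1/2$ the viscosity can be changed at will. This is our
principal result.

\begin{theorem}\label{thm-flex}
Let $\nu>0$ and $\bar\nu\ge0$. There is a sequence of noises $\sigma^{(p)}$,
depending only on $\nu$ and $\bar\nu$, with
$\|\sigma^{(p)}\|_{C^{1/2}}\to0$ and the following property. Let $T>0$ and let
$\bar u$ solve \eqref{NS} on $[0,T]$. Assume that $\bar u(0)\in V^2$ and
$\|\bar u\|_{X_T}<\infty$ if $\bar\nu>0$, and that $\bar u\in C([0,T];V^5)$ if
$\bar\nu=0$. Then the solutions $(u^{(p)},\tau^{(p)})$ of \eqref{Ito} with
noise $\sigma^{(p)}$ and $u_0=\bar u(0)$ satisfy, for every $\delta>0$,
\[
\lim_{p\to\infty}\P\Big(\tau^{(p)}>T,\
\sup_{t\le T}\|u^{(p)}(t)-\bar u(t)\|_{L^2}\le\delta\Big)=1 .
\]
\end{theorem}

For $u_0\ne0$, solutions of \eqref{NS} with different viscosities have
different time derivatives at $t=0$. The two theorems therefore give the
following dichotomy.

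\begin{corollary}
Let $0\ne u_0\in V^2$, let $T>0$ be smaller than the lifespan of the
deterministic strong solution with viscosity $\nu$, and let $\theta\in(0,1]$.
The solutions of \eqref{Ito} converge to this solution in probability in
$C([0,T];L^2)$, along every sequence of noises tending to zero in $C^\theta$,
if and only if $\theta>1/2$.
\end{corollary}

\begin{remark}
The corrector $S$ contains the term
$\frac12\sum_k\sigma_k\times(\omega\cdot\nabla\sigma_k)$, in which two factors
share one derivative. This explains the exponent. Since Kolmogorov's exponent
$1/3$ is below the threshold, knowing the noise up to a small error in
$C^{1/3}$ does not determine the large-scale dynamics of \eqref{SNS}, even
approximately.
\end{remark}

\subsubsection{Global solutions}

A large value of $\bar\nu$ leads to the next result.

\begin{theorem}\label{thm-global}
Let $\nu,R,\varepsilon>0$. There is a noise $\sigma$ with
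$\|\sigma\|_{C^{1/2}}\le\varepsilon$ such that, for every $u_0\in V^2$ with
$\|u_0\|_2\le R$, the solution of \eqref{Ito} satisfies
$\P(\tau=\infty)\ge1-\varepsilon$.
\end{theorem}

Compared with \cite{ABL}, there is no hyperviscosity and the noise is small
instead of large. On the other hand, our data have one more derivative, and our
noise is not spatially homogeneous. The optimality of $1/2$ concerns the
scaling limit: Theorem~\ref{thm-rigid} says nothing beyond the lifespan of the
deterministic solution.

The paper is arranged as follows. Section~\ref{sec-prelim} contains estimates
for the noise and a stability lemma used throughout.
Theorem~\ref{thm-rigid} is proved in Section~\ref{sec-rigid}. In
Section~\ref{sec-alpha} we convert $\alpha$-tensors into viscosity, and in
Section~\ref{sec-limit} we convert noise into $\alpha$-tensors and prove
Theorems~\ref{thm-flex} and~\ref{thm-global}. The anisotropic product estimates
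are proved in the appendix.

\section{Preliminaries}\label{sec-prelim}

\subsection{Estimates for the noise operators}

Define
\[
\mathcal K(\sigma)=\sup_y\int_{\T^3}
\frac{\sum_k|\sigma_k(x)-\sigma_k(y)|^2}{d(x,y)^4}\,\dd x .
\]
For $\theta>1/2$ we have $\mathcal K(\sigma)\le C_\theta\|\sigma\|_{C^\theta}^2$.

\begin{lemma}\label{lem-mult}
There is an absolute constant $C$ such that, for every noise and every
$v\in V^{3/2}$,
\begin{align}
\sum_k\|L_kv\|_0^2&\le\|\sigma\|_\infty^2\|v\|_1^2,\label{L0}\\
\sum_k\|L_kv\|_{1/2}^2&\le C\|\sigma\|_\infty^2\|v\|_{3/2}^2
+C\mathcal K(\sigma)\|v\|_1^2,\label{L1}\\
\|Sv\|_{-1/2}&\le C\big(\|\sigma\|_\infty^2+\mathcal K(\sigma)\big)\|v\|_{3/2}.\label{S}
\end{align}
\end{lemma}

\begin{proof}
The first bound is immediate. The squared $H^{1/2}$-norm of $f$ is equivalent
to $\|f\|_{L^2}^2+\iint|f(x)-f(y)|^2d(x,y)^{-4}\,\dd x\,\dd y$. Writing the
increment of $\sigma_k\times f$ as
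$\sigma_k(x)\times(f(x)-f(y))+(\sigma_k(x)-\sigma_k(y))\times f(y)$, we get
\begin{equation}\label{mult}
\sum_k\|\sigma_k\times f\|_{H^{1/2}}^2
\le C\|\sigma\|_\infty^2\|f\|_{H^{1/2}}^2+C\mathcal K(\sigma)\|f\|_{L^2}^2 .
\end{equation}
The choice $f=\curl v$ gives \eqref{L1}. For $\phi\in V^{1/2}$,
\[
\langle Sv,\phi\rangle
=\frac12\sum_k\big\langle\curl(\sigma_k\times\curl v),\phi\times\sigma_k\big\rangle
\le C\sum_k\|\sigma_k\times\curl v\|_{H^{1/2}}\|\sigma_k\times\phi\|_{H^{1/2}} .
\]
The Cauchy--Schwarz inequality and \eqref{mult} now give \eqref{S}.
\end{proof}

\subsection{Two scales of spaces and a stability lemma}\label{subs-stab}

We use two families of Hilbert norms $|\cdot|_s$ on divergence free fields with
zero mean. The \emph{critical scale} is $|v|_s=\|v\|_{s+1/2}$. The
\emph{anisotropic scale} depends on a parameter $\Lambda\ge1$ and is given by
\begin{equation}\label{aniso}
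|v|_s^2=\Lambda\|v\|_s^2+\|(-\Delta)^{s/2}\curl_hv\|_{L^2}^2,\qquad
\curl_hv=\big((\curl v)_1,(\curl v)_2\big).
\end{equation}
It satisfies $\|v\|_s\le|v|_s\le C\|v\|_{s+1}$. In either case, $E^s$ denotes
the associated space and $(\cdot,\cdot)$ the inner product of $E^0$, extended
to $E^{-1}\times E^1$. Both scales satisfy $|v|_{1/2}^2\le|v|_0|v|_1$ and, for
some $b>0$,
\begin{equation}\label{bilinear}
|B(u,v)|_{-1}\le b\,|u|_{1/2}|v|_{1/2}.
\end{equation}
In the critical scale this follows from $H^1\subset L^6$ and
$L^{3/2}\subset H^{-1/2}$. For the anisotropic scale see Lemma~\ref{lem-app}.

Let $A:E^1\to E^{-1}$ and $L_k:E^1\to E^0$ be bounded operators. We say that
they are \emph{coercive} with constants $c>0$ and $C_0\ge0$ if
\begin{equation}\label{coercive}
2(Av,v)+2\sum_k|L_kv|_0^2\le-c|v|_1^2+C_0|v|_0^2,\qquad v\in E^1 .
\end{equation}
Suppose that \eqref{coercive} holds in the critical scale for $A=\nu\Delta+S$.
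By \eqref{bilinear}, Assumption~3.1 of Agresti and Veraar \cite{AV} is then
satisfied, with their parameters $\rho=1$ and $\beta=3/4$. Their Theorem~3.3
gives, for $u_0\in V^{1/2}$, a unique maximal solution $(u,\tau)$ of
\eqref{Ito} in the class stated in Section~\ref{subs-noise}, and
\begin{equation}\label{blowup}
\sup_{t<\tau}\|u(t)\|_{1/2}^2+\int_0^\tau\|u\|_{3/2}^2\,\dd t=\infty
\quad\text{a.s. on }\{\tau<\infty\}.
\end{equation}

The next lemma will be applied to the difference $w$ between an exact solution
and an approximate solution $U$.

\begin{lemma}\label{lem-stab}
Assume \eqref{coercive} in one of the two scales, and let $T,M>0$. Let $U$, $f$
and $g_k$ be progressively measurable, with $U\in L^4(0,T;E^{1/2})$ a.s. Let
$\tau>0$ be the limit of a sequence of stopping times. On $[0,T]\cap[0,\tau)$,
let $w$ be an adapted process, continuous in $E^0$ and locally square
integrable in $E^1$, with $w(0)$ deterministic and
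\begin{equation}\label{error}
\dd w=\big[Aw+B(w,w)+B(U,w)+B(w,U)+f\big]\dd t+\sum_k(L_kw+g_k)\,\dd W^k_t .
\end{equation}
Suppose that $\sup_{t<\tau}|w|_0^2+\int_0^\tau|w|_1^2\,\dd t=\infty$ a.s. on
$\{\tau\le T\}$, and that
\[
\mathcal E:=|w(0)|_0^2+\E\int_0^T\Big(|f|_{-1}^2+\sum_k|g_k|_0^2\Big)\dd t<\infty .
\]
Put $\delta_0=c/(8b)$. There is $C_*\ge1$, depending only on $b,c,C_0,M$ and an
upper bound for $T$, such that the following hold.
\begin{enumerate}
\item[\rm(i)] For $0<\delta\le\delta_0$,
\[
\P\Big(\tau>T,\ \sup_{t\le T}|w|_0<\delta\Big)
\ge1-\P\Big(\int_0^T|U|_{1/2}^4\,\dd t>M\Big)-C_*\delta^{-2}\mathcal E .
\]
\item[\rm(ii)] In the deterministic case $L_k=g_k=0$, if
$\int_0^T|U|_{1/2}^4\,\dd t\le M$ and $C_*\mathcal E<\delta_0^2$, then $\tau>T$
and $\sup_{t\le T}|w|_0^2+\int_0^T|w|_1^2\,\dd t\le C_*\mathcal E$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as $|w|_0\le\delta_0$, estimate \eqref{bilinear} gives
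$2|(B(w,w),w)|\le2b|w|_0|w|_1^2\le\frac c4|w|_1^2$. By Young's inequality,
\begin{align*}
2\big|\big(B(U,w)+B(w,U)+f,w\big)\big|
&\le4b|U|_{1/2}|w|_0^{1/2}|w|_1^{3/2}+2|f|_{-1}|w|_1\\
&\le\frac c4|w|_1^2+C_1|U|_{1/2}^4|w|_0^2+C_1|f|_{-1}^2 .
\end{align*}
Set $Y(t)=\exp\big(-\int_0^t(C_0+C_1|U|_{1/2}^4)\,\dd s\big)$. It\^o's formula
and \eqref{coercive} yield
\begin{equation}\label{Ito-w}
\dd\big(Y|w|_0^2\big)+\frac c2Y|w|_1^2\,\dd t
\le\Big(C_1|f|_{-1}^2+2\sum_k|g_k|_0^2\Big)\dd t+\dd\mathcal M_t,
\end{equation}
where $\mathcal M$ is a local martingale.

In (i) we may assume $|w(0)|_0<\delta$. Let $\rho$ be the first time at which
$|w|_0=\delta$ or $\int_0^t|U|_{1/2}^4\,\dd s=M+1$, capped at $T\wedge\tau$.
Up to time $\rho$ we have $Y\ge\mathrm{e}^{-C_0T-C_1(M+1)}$. After
localization, \eqref{Ito-w} shows that $\E\int_0^\rho|w|_1^2\,\dd t<\infty$.
The assumption on $\tau$ then forces $\rho<\tau$ a.s., and Fatou's lemma gives
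$\E|w(\rho)|_0^2\le C_*\mathcal E$. On the event
$\{\int_0^T|U|_{1/2}^4\,\dd t\le M\}$, either $|w(\rho)|_0=\delta$, or
$\rho=T<\tau$ and $\sup_{t\le T}|w|_0<\delta$. Chebyshev's inequality proves
(i).

In the deterministic case $\mathcal M=0$. Integrating \eqref{Ito-w} and
enlarging $C_*$ gives the bound in (ii) as long as $|w|_0\le\delta_0$. Since
$C_*\mathcal E<\delta_0^2$, this level is never reached, and $\tau>T$.
\end{proof}

\subsection{Mean-field equations}

Let $\mathcal A$ be the class of operators
\[
A_{\mu,\beta}v=\Delta_\mu v+\Pi(\beta\curl v),\qquad
\Delta_\mu=\sum_{i=1}^3\mu_i\partial_i^2,
\]
where $\mu\in(0,\infty)^3$ and $\beta=\diag(\beta_1,\beta_2,\beta_3)$ has real
trigonometric polynomials as entries. For $A\in\mathcal A$, an
\emph{$A$-solution} is a solution of
\[
\partial_tu=Au+B(u,u)
\]
which is continuous in $V^1$ and locally square integrable in $V^2$. The term
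containing $\beta$ is of lower order, so the classical theory of strong
solutions applies. Each $u_0\in V^1$ has a unique maximal $A$-solution, which
continues as long as $\|u\|_1$ stays bounded. Moreover,
\[
\frac{\dd}{\dd t}\|u\|_1^2+\min_i\mu_i\,\|u\|_2^2\le C_A(1+\|u\|_1^4)\|u\|_1^2 .
\]
This has two consequences, with constants depending on $A$ and $T$.
\begin{enumerate}
\item[(F1)] If $\|u_0\|_1$ is small enough, the solution exists on $[0,T]$ and
$\|u\|_{X_T}\le C\|u_0\|_1$.
\item[(F2)] If $\sup_{t\le T}\|u\|_1\le R$, then
$\|u\|_{X_T}\le C_R\sup_{t\le T}\|u\|_1$.
\end{enumerate}
In the anisotropic scale, \eqref{app2} and Young's inequality also give
\begin{equation}\label{continuation}
\frac{\dd}{\dd t}\|u\|_1^2+\min_i\mu_i\,\|u\|_2^2
\le C_A\big(1+|u|_{1/2}^4\big)\|u\|_1^2 .
\end{equation}
Hence an $A$-solution continues as long as $\sup|u|_0^2+\int|u|_1^2\,\dd t$ is
finite in that scale.

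\begin{definition}
Let $A\in\mathcal A$ and $R>0$. We denote by $\mathcal S_R(A)$ the set of
$A$-solutions $u$, defined on some interval $[0,T]$ with $T\le R$, such that
$\|u(0)\|_2+\|u\|_{X_T}\le R$. We call $A$ \emph{$R$-dissipative} if there are
$C,\lambda>0$ such that every $A$-solution with $\|u(0)\|_2\le R$ is global and
satisfies $\|u(t)\|_1\le C\mathrm{e}^{-\lambda t}\|u(0)\|_2$.
\end{definition}

\section{Small noises above the threshold}\label{sec-rigid}

The results of the previous section already give the

\begin{proof}[Proof of Theorem~\ref{thm-rigid}]
We work in the critical scale, with $A=\nu\Delta+S$. By Lemma~\ref{lem-mult},
\[
2(Av,v)+2\sum_k|L_kv|_0^2\le-\big(2\nu-C_\theta\|\sigma\|_{C^\theta}^2\big)|v|_1^2 .
\]
Thus \eqref{coercive} holds with $c=\nu$ and $C_0=0$ if $\varepsilon_0$ is
small. The difference $w=u-\bar u$ solves \eqref{error} with $U=\bar u$,
$f=S\bar u$, $g_k=L_k\bar u$ and $w(0)=0$. By Lemma~\ref{lem-mult} again,
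$\mathcal E\le C\|\sigma\|_{C^\theta}^2\int_0^T\|\bar u\|_{3/2}^2\,\dd t$. By
interpolation, $\bar u\in L^4(0,T;V^1)$. In view of \eqref{blowup}, we may
apply Lemma~\ref{lem-stab}(i) with $M=1+\int_0^T\|\bar u\|_1^4\,\dd t$.
\end{proof}

\section{Eddy viscosity by oscillating $\alpha$-tensors}\label{sec-alpha}

This section is deterministic, and $|\cdot|_s$ always refers to the anisotropic
scale. We will show that the viscosity of an operator in $\mathcal A$ can be
replaced by any other one, with little effect on the solutions, provided that
the tensor $\beta$ is suitably modified.

We begin by changing a single coefficient. Fix $A=A_{\mu,\beta}\in\mathcal A$
and $\mu'=(\mu_1,\mu_2,\mu_3')$ with $|\mu_3-\mu_3'|<\mu_3'/2$. Choose
$\varsigma\in\{1,-1\}$ and $\gamma\ge0$ such that
\begin{equation}\label{gamma}
\mu_3'-\mu_3=\frac{\varsigma\gamma^2}{2\mu_1};\qquad\text{then}\quad
q:=\frac{\gamma}{\sqrt{\mu_1\mu_3'}}<1 .
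\end{equation}
Let $\beta'=\beta-\frac{\gamma^2}{2\mu_1^2}\beta_3\,e_2\otimes e_2$. For an
integer $N\ge1$, define
\begin{gather*}
A_N=D+F+G_N,\qquad D=\Delta_{\mu'},\qquad Fv=\Pi(\beta'\curl v),\\
G_Nv=\Pi\big(N\gamma\cos(Nx_1)\diag(1,\varsigma,0)\curl v\big).
\end{gather*}
Then $A_N$ belongs to $\mathcal A$ and has viscosity $\mu'$. The operator $G_N$
involves only $\curl_hv$, and its coefficient does not depend on $x_3$.
Consequently,
\begin{equation}\label{shear}
\curl_hG_Nv=N\gamma\cos(Nx_1)\,\Theta\,\partial_3\curl_hv,\qquad
\Theta(\xi_1,\xi_2):=(-\varsigma\xi_2,\xi_1).
\end{equation}
Since $\Theta^2=-\varsigma I$, this is transport by a pair of opposite shear
flows, with real velocities if $\varsigma=-1$ and imaginary velocities if
$\varsigma=1$.

\subsection{Uniform coercivity and correctors}

\begin{lemma}\label{lem-coercive}
There are $\Lambda,c,C_0$, independent of $N$, such that $A_N$ satisfies
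\eqref{coercive}, with $L_k=0$, in the scale \eqref{aniso}.
\end{lemma}

\begin{proof}
By density, we may take $v$ smooth. Let $\xi=\curl_hv$ and
$\mu_*=\min_i\mu_i'$. Integrating by parts in $x_1$ and then in $x_3$,
\[
\int N\gamma\cos(Nx_1)\,\xi\cdot\Theta\partial_3\xi\,\dd x
=-\gamma\int\sin(Nx_1)\big(\partial_1\xi\cdot\Theta\partial_3\xi
-\partial_3\xi\cdot\Theta\partial_1\xi\big)\dd x .
\]
The right-hand side is at most
$2\gamma\|\partial_1\xi\|_{L^2}\|\partial_3\xi\|_{L^2}
\le q\big(\mu_1\|\partial_1\xi\|_{L^2}^2+\mu_3'\|\partial_3\xi\|_{L^2}^2\big)$.
Also, $|\langle\curl_hFv,\xi\rangle|\le C\|v\|_1\|\nabla\xi\|_{L^2}$. Hence
\eqref{shear} and Young's inequality give
\begin{equation}\label{co1}
\langle\curl_hA_Nv,\xi\rangle
\le-\tfrac12(1-q)\mu_*\|\nabla\xi\|_{L^2}^2+C'\|v\|_1^2 .
\end{equation}
Next,
$\langle G_Nv,v\rangle=-\gamma\int\sin(Nx_1)\,\partial_1(v_1\xi_1+\varsigma v_2\xi_2)\,\dd x$,
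so that
\begin{equation}\label{co2}
\langle A_Nv,v\rangle\le-\mu_*\|v\|_1^2+C\|v\|_1\|v\|_0
+\gamma\big(\|v\|_1\|\xi\|_{L^2}+\|v\|_0\|\nabla\xi\|_{L^2}\big).
\end{equation}
The constants $C,C'$ do not depend on $N$. Take $\Lambda=\max\{1,2C'/\mu_*\}$,
multiply \eqref{co2} by $\Lambda$ and add \eqref{co1}. This gives
$(A_Nv,v)\le-\frac12(1-q)\mu_*|v|_1^2+C|v|_0|v|_1$, and Young's inequality
concludes the proof.
\end{proof}

We keep this value of $\Lambda$ for the present operator $A_N$.

\begin{lemma}\label{lem-corrector}
Fix $m\ge1$. For all large $N$ there is a linear map $\chi_N:P_mV^0\to V^2$
such that, for $U\in P_mV^0$ and $s\in\{0,\frac12,1\}$,
\[
|\chi_NU|_s\le C_mN^{s-1}\|U\|_0,\qquad
\big|A_N(U+\chi_NU)-AU\big|_{-1}\le C_mN^{-1}\|U\|_0 .
\]
\end{lemma}

\begin{proof}
For $\ell\in\{0,1,2\}$, we write $f=O_\ell(N^p)$ if
$f=\mathrm{e}^{\mathrm{i}\ell Nx_1}f_++\mathrm{e}^{-\mathrm{i}\ell Nx_1}f_-$,
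where $f_\pm$ are trigonometric polynomials of degree bounded independently of
$N$, with coefficients bounded by $C_mN^p\|U\|_0$. For large $N$, different
values of $\ell$ correspond to disjoint sets of frequencies. These classes are
preserved by $\Pi$, $\partial_2$, $\partial_3$ and multiplication by $\beta'$,
while $\partial_1$ costs a factor $N$. If $f=O_1(N^p)$, then
\begin{equation}\label{Dinv}
-D^{-1}f=(\mu_1N^2)^{-1}f+O_1(N^{p-3}).
\end{equation}
Define
\[
U_1=-D^{-1}G_NU,\qquad U_2=-D^{-1}FU_1,\qquad\chi_NU=U_1+U_2 .
\]
Then $U_1=O_1(N^{-1})$, $U_2=O_1(N^{-2})$ and
\begin{equation}\label{expand}
A_N(U+\chi_NU)=DU+FU+FU_2+G_N\chi_NU .
\end{equation}

Let $\Omega=\curl U$ and $\Omega_h=\curl_hU$. We have
$(\curl G_NU)_3=-\varsigma\gamma N^2\sin(Nx_1)\Omega_2+O_1(N)$. Together with
\eqref{shear} and \eqref{Dinv}, this gives
\begin{align*}
\curl_hU_1&=\frac{\gamma}{\mu_1N}\cos(Nx_1)\,\Theta\partial_3\Omega_h+O_1(N^{-2}),\\
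(\curl U_1)_3&=-\frac{\varsigma\gamma}{\mu_1}\sin(Nx_1)\,\Omega_2+O_1(N^{-1}).
\end{align*}
Since $\beta'$ is diagonal and $\beta_3'=\beta_3$, it follows that
$\beta'\curl U_1=-\frac{\varsigma\gamma}{\mu_1}\beta_3\sin(Nx_1)\Omega_2e_3+O_1(N^{-1})$.
Using $\curl_h(\phi e_3)=(\partial_2\phi,-\partial_1\phi)$ and \eqref{Dinv}, we
find
\begin{equation}\label{xiN}
\curl_h\chi_NU=\frac{\gamma}{\mu_1N}\cos(Nx_1)
\Big(\Theta\partial_3\Omega_h+\frac{\varsigma\beta_3}{\mu_1}(0,\Omega_2)\Big)
+O_1(N^{-2}).
\end{equation}
Both $\chi_NU$ and $\curl_h\chi_NU$ are therefore $O_1(N^{-1})$, which proves
the first assertion.

Insert \eqref{xiN} into the definition of $G_N$ and use
$2\cos^2y=1+\cos2y$. We obtain
\[
G_N\chi_NU=\frac{\gamma^2}{2\mu_1}\,
\Pi\Big(\varsigma\,e_3\times\partial_3\Omega+\frac{\beta_3}{\mu_1}\Omega_2e_2\Big)
+O_0(N^{-1})+h_N,\qquad h_N=O_2(1).
\]
Now $e_3\times\Omega=\nabla(U\cdot e_3)-\partial_3U$, and hence
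$\Pi(e_3\times\partial_3\Omega)=-\partial_3^2U$. By \eqref{gamma} and the
definition of $\beta'$, the first term on the right equals
\[
(\mu_3-\mu_3')\partial_3^2U+\Pi\big((\beta-\beta')\curl U\big)=AU-DU-FU .
\]
By \eqref{shear} and \eqref{xiN}, we also have $\curl_hh_N=O_2(1)$, so that
$|h_N|_{-1}\le C_mN^{-1}\|U\|_0$. Finally, $FU_2=O_1(N^{-1})$ and
$|\cdot|_{-1}\le C\|\cdot\|_0$. The second assertion now follows from
\eqref{expand}.
\end{proof}

\subsection{Convergence of solutions}

The error in the next statement is proportional to the size of the solution.
This will let us use it near zero as well.

\begin{proposition}\label{prop-step}
Let $R,\varepsilon>0$. The following holds for all sufficiently large $N$. Let
$\bar u$ be an $A$-solution on $[0,T]$, with $T\le R$ and
$\varrho:=\|\bar u\|_{X_T}+|\bar u(0)|_1\le R$. Then the $A_N$-solution $u$
with $u(0)=\bar u(0)$ exists on $[0,T]$, and for $t\le T$,
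\[
\|u(t)-\bar u(t)\|_0\le\varepsilon\varrho,\qquad
|u(t)|_0\le|\bar u(t)|_0+\varepsilon\varrho,\qquad
\int_0^T|u|_{1/2}^4\,\dd t\le C_R .
\]
\end{proposition}

\begin{proof}
Constants may depend on $R$, and only those written $C_m$ depend on $m$. Set
$U=P_m\bar u$ and $Q_m=I-P_m$. Then $\partial_tU=AU+B(U,U)+r_m$, where
\[
r_m=-Q_m\Pi(\beta\curl\bar u)+\Pi(\beta\curl Q_m\bar u)
-Q_mB(\bar u,\bar u)+B(Q_m\bar u,\bar u)+B(U,Q_m\bar u).
\]
Sobolev's inequalities give $\|B(u,v)\|_{1/2}\le C\|u\|_1\|v\|_2$ and
\[
\|B(u,v)\|_0\le C\min\big\{\|u\|_{1/2}\|v\|_2,\ \|u\|_1\|v\|_{3/2}\big\}.
\]
Therefore $\|r_m\|_0\le Cm^{-1/2}(1+\|\bar u\|_1)\|\bar u\|_2$, and
\[
\|r_m\|_{L^2(0,T;V^0)}\le Cm^{-1/2}\varrho,\qquad
\|\partial_tU\|_{L^2(0,T;V^0)}\le C\varrho .
\]
Let $U_N=U+\chi_NU$. The difference $w=u-U_N$ solves the deterministic version
of \eqref{error}, with operator $A_N$, with $U_N$ in place of $U$, and with
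\[
f=-r_m+(A_NU_N-AU)+\big(B(U_N,U_N)-B(U,U)\big)-\chi_N\partial_tU .
\]
Its initial value is $w(0)=Q_m\bar u(0)-\chi_NU(0)$, and
$|Q_m\bar u(0)|_0\le m^{-1}\varrho$. By Lemma~\ref{lem-corrector} and
\eqref{bilinear},
\[
\mathcal E^{1/2}\le\big(Cm^{-1/2}+C_mN^{-1/2}\big)\varrho .
\]
Moreover,
$\int_0^T|U|_{1/2}^4\,\dd t\le C\int_0^T\|\bar u\|_1^2\|\bar u\|_2^2\,\dd t\le C$
and $|\chi_NU|_{1/2}\le C_mN^{-1/2}\varrho$. Hence, for $N$ large depending on
$m$, we have $\int_0^T|U_N|_{1/2}^4\,\dd t\le M$, with $M$ independent of $m$
and $N$.

By Lemma~\ref{lem-coercive}, the constants in Lemma~\ref{lem-stab} are
independent of $m$ and $N$. The assumption on $\tau$ in that lemma follows from
\eqref{continuation}. Choosing first $m$ and then $N$ large, we conclude that
$u$ exists on $[0,T]$ and that
$\sup_{t\le T}|w|_0^2+\int_0^T|w|_1^2\,\dd t\le(\varepsilon\varrho/3)^2$; here
we may assume $\varepsilon\le1$. We can also arrange that
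$|\chi_NU|_0\le\varepsilon\varrho/3$ and
$\|Q_m\bar u\|_0\le\varepsilon\varrho/3$. Since $u=P_m\bar u+\chi_NU+w$ and
$|P_m\bar u|_0\le|\bar u|_0$, the three assertions follow.
\end{proof}

\begin{lemma}\label{lem-diss}
If $A$ is $R$-dissipative, then so is $A_N$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
By (F1), an $A$-solution with $\|\bar u(0)\|_1$ small satisfies
$\|\bar u(t_0)\|_2\le C\|\bar u(0)\|_1\le R$ at some time $t_0\le1$. Hence
there is $r_0>0$ such that
\begin{equation}\label{Adecay}
\|\bar u(t)\|_1\le C\mathrm{e}^{-\lambda t}\|\bar u(0)\|_1
\quad\text{whenever }\|\bar u(0)\|_1\le r_0 .
\end{equation}

\textbf{Step 1: Small data.} Apply Lemma~\ref{lem-stab}(ii) with $U=f=0$. There
are $r_1,C_2$, independent of $N$, such that every $A_N$-solution with
$u_0\in V^1$ and $|u_0|_0\le r_1$ exists on $[0,1]$ and satisfies
\begin{equation}\label{unit}
\sup_{t\le1}|u|_0^2+\int_0^1|u|_1^2\,\dd t\le C_2^2|u_0|_0^2 .
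\end{equation}
We may assume $C_2r_1\le r_0$. Pick $t_1\le1$ with
$|u(t_1)|_1\le C_2|u_0|_0$, and let $\bar u$ be the $A$-solution starting from
$u(t_1)$. By \eqref{Adecay},
$|\bar u(t)|_0\le C_3\mathrm{e}^{-\lambda t}|u_0|_0$. Fix $T_1\ge1$ with
$C_3\mathrm{e}^{-\lambda T_1}\le1/4$. By (F2), the quantity $\varrho$
associated with $\bar u$ on $[0,T_1]$ is at most $C_4|u_0|_0$. The constants
$C_3,C_4,T_1$ do not depend on $N$ or $u_0$.

Proposition~\ref{prop-step}, with $\varepsilon=1/(4C_4)$, shows that for large
$N$ we have $|u|_0\le C|u_0|_0$ on $[0,t_1+T_1]$ and
$|u(t_1+T_1)|_0\le\frac12|u_0|_0$. By iteration, $u$ is global and
\begin{equation}\label{small}
|u(t)|_0\le C_5\mathrm{e}^{-\lambda't}|u_0|_0,
\end{equation}
with $C_5\ge1$ and $\lambda'>0$ independent of $N$. Put $r_2=r_1/C_5$.

\textbf{Step 2: Large data.} Let $\|u_0\|_2\le R$, and let $\bar u$ be the
$A$-solution with this datum. Choose $T_2$, independent of $u_0$, such that
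$|\bar u(T_2)|_0\le\frac{r_2}{2R}\|u_0\|_2$. On $[0,T_2]$ we have
$\varrho\le C\|u_0\|_2$ by (F2). For large $N$, Proposition~\ref{prop-step}
gives existence of $u$ on $[0,T_2]$, together with
\[
|u(T_2)|_0\le\frac{r_2}{R}\|u_0\|_2,\qquad\int_0^{T_2}|u|_{1/2}^4\,\dd t\le C .
\]
By \eqref{small}, $u$ is global and, for $t\ge T_2$,
$|u(t)|_0\le\min\{r_1,C\mathrm{e}^{-\lambda't}\|u_0\|_2\}$.

\textbf{Step 3: Decay in $V^1$.} Now fix $N$. For $t\ge T_2$, estimate
\eqref{unit} gives $\int_t^{t+1}|u|_{1/2}^4\,\dd s\le C$ and
$\int_t^{t+1}\|u\|_1^2\,\dd s\le C|u(t)|_0^2$. Apply Gronwall's lemma to
\eqref{continuation}, starting at a time in $[t,t+1]$ at which $\|u\|_1^2$ does
not exceed its average. This yields $\|u(t+1)\|_1\le C_N|u(t)|_0$. On
$[0,T_2+1]$, the same inequality gives $\|u\|_1\le C_N\|u_0\|_1$. Thus $A_N$ is
$R$-dissipative.
\end{proof}

We can now reach the viscosity $\nu$ of \eqref{SNS}.

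\begin{proposition}\label{prop-chain}
Let $A\in\mathcal A$ and $R,\varepsilon>0$. There are $R'>0$ and an operator
$A'\in\mathcal A$ of the form
\[
A'v=\nu\Delta v+\Pi(\alpha\curl v)
\]
with the following property. For every $\bar u\in\mathcal S_R(A)$, defined on
$[0,T]$, the $A'$-solution $u'$ with the same datum exists on $[0,T]$, belongs
to $\mathcal S_{R'}(A')$ and satisfies
$\sup_{t\le T}\|u'-\bar u\|_0\le\varepsilon$. If $A$ is $R$-dissipative, $A'$
can be chosen $R$-dissipative.
\end{proposition}

\begin{proof}
Join the viscosity $\mu^0$ of $A$ to $\mu^L=(\nu,\nu,\nu)$ by a finite sequence
in which $\mu^l$ and $\mu^{l+1}$ differ in a single coordinate $i$, with
$|\mu^l_i-\mu_i^{l+1}|<\mu_i^{l+1}/2$. Cyclic permutations of the coordinates
are rotations and preserve $\mathcal A$. The preceding construction therefore
applies to each value of $i$.

Start with $A^0=A$ and $R_0=R$. Given $A^l$ and $R_l$, we have
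$\varrho\le CR_l$ on $\mathcal S_{R_l}(A^l)$. Proposition~\ref{prop-step}
provides an operator $A^{l+1}\in\mathcal A$ with viscosity $\mu^{l+1}$, whose
solutions stay within $\varepsilon/L$, in $V^0$, of the corresponding elements
of $\mathcal S_{R_l}(A^l)$. By its last estimate and \eqref{continuation},
these solutions belong to $\mathcal S_{R_{l+1}}(A^{l+1})$ for some finite
$R_{l+1}$. By Lemma~\ref{lem-diss}, $R$-dissipativity can be preserved at each
step. Take $A'=A^L$ and $R'=R_L$.
\end{proof}

\section{Scaling limit of stochastic 3D Navier--Stokes equations}\label{sec-limit}

We return to the critical scale. Fix $A\in\mathcal A$ of the form
$Av=\nu\Delta v+\Pi(\alpha\curl v)$. Let $L_k$ and $S_n$ be the operators
associated with the helical noise $\sigma^{\alpha,n}$ of
Section~\ref{subs-noise}, and put $A^{(n)}=\nu\Delta+S_n$. Constants may depend
on $\nu$ and $\alpha$, but not on $n$.

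\begin{lemma}\label{lem-helical}
We have
\begin{gather}
\|\sigma^{\alpha,n}\|_\infty^2\le C2^{-n},\qquad
\|\sigma^{\alpha,n}\|_{C^{1/2}}^2\le C/n,\qquad
\mathcal K(\sigma^{\alpha,n})\le C,\label{sizes}\\
\|(A^{(n)}-A)v\|_{-1/2}\le C2^{-n}\|v\|_{3/2}.\label{corrector}
\end{gather}
For large $n$, the operators $A^{(n)}$ and $L_k$ satisfy \eqref{coercive} with
$c=\nu$ and $C_0$ independent of $n$.
\end{lemma}

\begin{proof}
By \eqref{helical}, $|\Psi_{j,\pm,l}|+2^{-l}|\nabla\Psi_{j,\pm,l}|\le C(n2^l)^{-1/2}$.
This gives the first bound in \eqref{sizes}. With $r=d(x,y)$, it also gives
\[
\sum_k|\sigma_k(x)-\sigma_k(y)|^2\le\frac Cn\sum_{l=n+1}^{2n}\min\{2^{-l},2^lr^2\}
\le\frac{Cr}n .
\]
The second bound follows. So does the third, because
$\int_0^\infty\min\{2^{-l},2^lr^2\}r^{-2}\,\dd r=2$ for every $l$.

Let $\omega=\curl v$. Since $\curl\Pi=\curl$, we have
$L_k^2v=\Pi\big(\sigma_k\times(\omega\cdot\nabla\sigma_k-\sigma_k\cdot\nabla\omega)\big)$.
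Drop the indices of $\Psi_{j,\pm,l}$. Adding the contributions of its real and
imaginary parts to the expression under $\Pi$, we obtain
\[
\mathrm{Re}\big(\overline\Psi\times(\omega\cdot\nabla\Psi-\Psi\cdot\nabla\omega)\big)
=\frac{\omega_j}n\,\mathrm{Re}\big(\mathrm{i}\bar\zeta\times\zeta\big)
+\frac{2^{-l}}n\,\mathrm{Re}\big(\bar\zeta\times(\omega\cdot\nabla\zeta-\zeta\cdot\nabla\omega)\big).
\]
The oscillating factors have cancelled, and the fields $\zeta$ are bounded in
$C^2$ uniformly in $l$. Since $\mathrm{i}\bar h_{j,\pm}\times h_{j,\pm}=\pm2e_j$,
we have $\mathrm{Re}(\mathrm{i}\bar\zeta\times\zeta)=\pm2a_{j,\pm}^2e_j+O(2^{-l})$
in $C^1$. Sum over the indices and use $a_{j,+}^2-a_{j,-}^2=\alpha_j$. Then
$S_nv=\Pi(\alpha\omega+\mathcal R_n\omega)$, where $\mathcal R_n$ is a first
order differential operator whose coefficients are $O(2^{-n})$ in $C^1$. This
proves \eqref{corrector}.

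Finally, \eqref{L1}, \eqref{sizes} and \eqref{corrector} give
\[
2(A^{(n)}v,v)+2\sum_k\|L_kv\|_{1/2}^2
\le-(2\nu-C2^{-n})\|v\|_{3/2}^2+C\|v\|_{1/2}\|v\|_{3/2}.
\]
Young's inequality gives the last assertion.
\end{proof}

Below, $n$ is large and $(u^n,\tau^n)$ is the solution of \eqref{Ito} with
noise $\sigma^{\alpha,n}$. The bound \eqref{L1} does not make the martingale
part small in $V^{1/2}$. We therefore subtract its leading contribution before
applying Lemma~\ref{lem-stab}.

\begin{proposition}\label{prop-noise}
Let $R,\varepsilon>0$. For all sufficiently large $n$ and every
$\bar u\in\mathcal S_R(A)$, defined on $[0,T]$, the solution with
$u^n(0)=\bar u(0)$ satisfies
\[
\P\Big(\tau^n>T,\ \sup_{t\le T}\|u^n-\bar u\|_0\le\varepsilon,\
\|u^n(T)-\bar u(T)\|_{1/2}\le\varepsilon\Big)\ge1-\varepsilon .
\]
\end{proposition}

\begin{proof}
Constants may depend on $R$. Consider the centered Gaussian process
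\[
z(t)=\sum_k\int_0^t\mathrm{e}^{\nu(t-s)\Delta}L_k\bar u(s)\,\dd W_s^k .
\]
By \eqref{L0}, \eqref{L1} and \eqref{sizes},
\[
\sup_{t\le T}\sum_k\|L_k\bar u\|_0^2\le C2^{-n},\qquad
\int_0^T\sum_k\|L_k\bar u\|_{1/2}^2\,\dd t\le C .
\]
Thus $z\in C([0,T];V^{1/2})$ a.s., and the energy estimates for the stochastic
heat equation in $V^0$ and $V^{1/2}$ give
\begin{equation}\label{z1}
\E\sup_{t\le T}\|z\|_0^2\le C2^{-n},\qquad\E\int_0^T\|z\|_{3/2}^2\,\dd t\le C .
\end{equation}
By the It\^o isometry and the smoothing of the heat semigroup,
\begin{equation}\label{z2}
\E\|z(t)\|_{1/2}^2\le C\int_0^t(t-s)^{-1/2}\sum_k\|L_k\bar u(s)\|_0^2\,\dd s
\le C2^{-n}.
\end{equation}
Gaussianity and interpolation give
$\E\|z(t)\|_1^4\le3(\E\|z(t)\|_1^2)^2\le3\,\E\|z(t)\|_{1/2}^2\,\E\|z(t)\|_{3/2}^2$.
Hence
\begin{equation}\label{z3}
\E\int_0^T\|z\|_1^4\,\dd t\le C2^{-n}.
\end{equation}

Let $U=\bar u+z$. Then $w=u^n-U$ solves \eqref{error} with operator $A^{(n)}$,
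with $w(0)=0$, $g_k=L_kz$ and
\[
f=(A^{(n)}-A)U+\Pi(\alpha\curl z)+B(U,U)-B(\bar u,\bar u).
\]
By \eqref{corrector}, \eqref{bilinear} and \eqref{L1},
\begin{align*}
\|f\|_{-1/2}&\le C2^{-n}\|U\|_{3/2}+C\|z\|_{1/2}+C(1+\|z\|_1)\|z\|_1,\\
\sum_k\|g_k\|_{1/2}^2&\le C2^{-n}\|z\|_{3/2}^2+C\|z\|_1^2 .
\end{align*}
Estimates \eqref{z1}--\eqref{z3} imply $\mathcal E\le C2^{-n/2}$. With
$M=8R^5+1$, they also imply $\P(\int_0^T\|U\|_1^4\,\dd t>M)\le C2^{-n}$. By
\eqref{blowup} and Lemma~\ref{lem-stab}(i), for $\delta\le\delta_0$,
\[
\P\Big(\tau^n>T,\ \sup_{t\le T}\|w\|_{1/2}<\delta\Big)\ge1-C\delta^{-2}2^{-n/2}.
\]
Since $u^n-\bar u=w+z$, the conclusion follows from \eqref{z1} and \eqref{z2}.
\end{proof}

For global existence we need one more ingredient, a small data result that is
uniform in $n$.

\begin{lemma}\label{lem-small}
Suppose that $A$ is $R$-dissipative for some $R>0$. There are $r,C>0$ such
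that, for all large $n$, all $u_0\in V^{1/2}$, $T\ge0$ and $0<\eta<r$,
\[
\P\big(T<\tau^n<\infty,\ \|u^n(T)\|_{1/2}\le\eta\big)\le C\eta^2 .
\]
\end{lemma}

\begin{proof}
Let $v\in V^2$, and let $\bar u^\kappa$ be the $A$-solution with datum
$\kappa v$, for small $\kappa>0$. On bounded time intervals, (F2) shows that
$B(\bar u^\kappa,\bar u^\kappa)=O(\kappa^2)$ in $L^2_tV^0$. Hence
$\kappa^{-1}\bar u^\kappa(t)\to\mathrm{e}^{tA}v$ in $V^1$ as $\kappa\to0$, and
$\|\mathrm{e}^{tA}v\|_1\le C\mathrm{e}^{-\lambda t}\|v\|_2$. The linear
parabolic estimates for $A$ give
\[
\|\mathrm{e}^Av\|_2^2+\int_0^1\|\mathrm{e}^{tA}v\|_{1/2}^2\,\dd t\le C\|v\|_{-1/2}^2 .
\]
It follows that
$\mathcal Q(v,v')=\int_0^\infty(\mathrm{e}^{tA}v,\mathrm{e}^{tA}v')\,\dd t$ is
a bounded, symmetric, nonnegative form on $V^{-1/2}$. For $v\in V^{3/2}$, it
satisfies $2\mathcal Q(v,Av)=-\|v\|_{1/2}^2$.

Let $\Phi(v)=\|v\|_{1/2}^2+C_0\mathcal Q(v,v)$, with $C_0$ from
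Lemma~\ref{lem-helical}. Then $\|v\|_{1/2}^2\le\Phi(v)\le C\|v\|_{1/2}^2$.
Write $u=u^n$. By It\^o's formula, \eqref{coercive}, \eqref{bilinear},
\eqref{L0} and Lemma~\ref{lem-helical}, the drift of $\Phi(u)$ is at most
\begin{align*}
&-\nu\|u\|_{3/2}^2+C_0\|u\|_{1/2}^2+2b\|u\|_{1/2}\|u\|_{3/2}^2\\
&\qquad+C_0\Big[-\|u\|_{1/2}^2
+C\|u\|_{-1/2}\big(2^{-n}\|u\|_{3/2}+\|u\|_1^2\big)+C2^{-n}\|u\|_1^2\Big]\\
&\le-\big(\nu-C2^{-n}-C\|u\|_{1/2}\big)\|u\|_{3/2}^2 .
\end{align*}
For $r$ small and $n$ large, this is at most $-\frac\nu2\|u\|_{3/2}^2$ as long
as $\|u\|_{1/2}\le r$.

Consider the event $\Gamma=\{\tau^n>T,\ \|u(T)\|_{1/2}\le\eta\}$, which is
determined at time $T$. On $\Gamma$, let $\rho$ be the first time after $T$ at
which $\|u\|_{1/2}=r$, capped at $\tau^n$. Localization and Fatou's lemma give
\[
r^2\,\P(\Gamma\cap\{\rho<\tau^n\})\le C\eta^2,\qquad
\E\Big[\mathbf 1_\Gamma\int_T^\rho\|u\|_{3/2}^2\,\dd t\Big]\le C\eta^2 .
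\]
By the second bound and \eqref{blowup}, $\tau^n=\infty$ a.s. on
$\Gamma\cap\{\rho=\tau^n\}$. The first bound finishes the proof.
\end{proof}

It remains to assemble the two stages.

\begin{proof}[Proof of Theorem~\ref{thm-flex}]
For an integer $p\ge1$, let $\nu_p=\bar\nu$ if $\bar\nu>0$, and $\nu_p=1/p$ if
$\bar\nu=0$. Apply Proposition~\ref{prop-chain} to the operator $\nu_p\Delta$,
with $R=p$ and $\varepsilon=1/p$. It provides a tensor $\alpha^p$ and a number
$R'$. Next choose $n=n(p)$ so large that Proposition~\ref{prop-noise} holds for
this tensor, with parameters $R'$ and $1/p$, and that
$\sigma^{(p)}:=\sigma^{\alpha^p,n}$ satisfies
$\|\sigma^{(p)}\|_{C^{1/2}}\le1/p$. For every
$\bar u_p\in\mathcal S_p(\nu_p\Delta)$, defined on $[0,T]$, the solution with
the same datum then satisfies
\begin{equation}\label{final}
\P\Big(\tau^{(p)}>T,\ \sup_{t\le T}\|u^{(p)}-\bar u_p\|_0\le2/p\Big)\ge1-1/p .
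\end{equation}
If $\bar\nu>0$, the given solution $\bar u$ belongs to
$\mathcal S_p(\nu_p\Delta)$ for all large $p$, and the theorem follows.

If $\bar\nu=0$, let $\bar u_p$ be the Navier--Stokes solution with viscosity
$1/p$ and datum $\bar u(0)$. As in the classical inviscid limit \cite{Kato},
the $H^3$ energy estimate for $y=\bar u_p-\bar u$ reads
\[
\frac{\dd}{\dd t}\|y\|_3\le C\big(\|\bar u\|_4+\|y\|_3\big)\|y\|_3
+p^{-1}\|\bar u\|_5,\qquad y(0)=0 .
\]
For large $p$, the solution $\bar u_p$ therefore exists on $[0,T]$ and
$\sup_{t\le T}\|y\|_3\le C/p$. In particular
$\bar u_p\in\mathcal S_p(\nu_p\Delta)$, and \eqref{final} again gives the
conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-global}]
Solutions of \eqref{NS} satisfy
\[
\frac{\dd}{\dd t}\|\bar u\|_1^2+2\bar\nu\|\bar u\|_2^2
\le C\|\bar u\|_1^{3/2}\|\bar u\|_2^{3/2}\le C\|\bar u\|_1\|\bar u\|_2^2 .
\]
Hence $\bar\nu\Delta$ is $R$-dissipative when $\bar\nu\ge CR$. By
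Proposition~\ref{prop-chain}, there is an $R$-dissipative operator
$Av=\nu\Delta v+\Pi(\alpha\curl v)$.

Take $r$ and $C$ from Lemma~\ref{lem-small}, and choose $\eta<r$ with
$C\eta^2\le\varepsilon/2$. Choose $T$ such that every $A$-solution with
$\|\bar u(0)\|_2\le R$ satisfies $\|\bar u(T)\|_1\le\eta/2$. By (F2), the
restrictions of these solutions to $[0,T]$ lie in a single set
$\mathcal S_{R''}(A)$. For large $n$, Proposition~\ref{prop-noise} gives
\[
\P\big(\tau^n>T,\ \|u^n(T)\|_{1/2}\le\eta\big)\ge1-\varepsilon/2
\]
for all data in the ball. Lemma~\ref{lem-small} then yields
$\P(\tau^n=\infty)\ge1-\varepsilon$. By \eqref{sizes}, we also have
$\|\sigma^{\alpha,n}\|_{C^{1/2}}\le\varepsilon$ for large $n$.
\end{proof}

\appendix
\section{Anisotropic product estimates}

Here we prove the two nonlinear estimates used in the scale \eqref{aniso}. The
constants depend only on $\Lambda$.

\begin{lemma}\label{lem-app}
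In the anisotropic scale, \eqref{bilinear} holds, and
\begin{equation}\label{app2}
\|B(u,u)\|_0\le C|u|_{1/2}\|u\|_1^{1/2}\|u\|_2^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $v_h=(v_1,v_2)$ and $\nabla_h=(\partial_1,\partial_2)$. If $\Div v=0$,
two integrations by parts give
$\int\partial_3v_h\cdot\nabla_hv_3\,\dd x=-\|\partial_3v_3\|_{L^2}^2$.
Therefore
\[
\|\curl_hv\|_{L^2}^2=\|\partial_3v_h\|_{L^2}^2+\|\nabla_hv_3\|_{L^2}^2
+2\|\partial_3v_3\|_{L^2}^2 .
\]
Applied to $(-\Delta)^{1/4}v$, this identity shows that
\begin{equation}\label{a1}
\|v\|_{H^{1/2}}+\|\partial_3v\|_{H^{1/2}}+\|\nabla v_3\|_{H^{1/2}}\le C|v|_{1/2}.
\end{equation}

Let the subscripts $h$ and $3$ denote norms in $(x_1,x_2)$ and in $x_3$.
Minkowski's inequality and the embedding $H^{1/2}(\T^2)\subset L^4(\T^2)$ give
$\|g\|_{L^4_h(L^2_3)}\le\|g\|_{L^2_3(L^4_h)}\le C\|g\|_{H^{1/2}}$. Since
$H^1(\T)\subset L^\infty(\T)$, we obtain
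\begin{equation}\label{a2}
\|fg\|_{L^2}\le\|f\|_{L^4_h(L^\infty_3)}\|g\|_{L^4_h(L^2_3)}
\le C\big(\|f\|_{H^{1/2}}+\|\partial_3f\|_{H^{1/2}}\big)\|g\|_{H^{1/2}} .
\end{equation}
By \eqref{a1} and \eqref{a2},
\[
\|u\otimes v\|_{L^2}+\|\partial_3(u\otimes v)\|_{L^2}+\|u\cdot\nabla v_3\|_{L^2}
\le C|u|_{1/2}|v|_{1/2}.
\]
The first term on the left controls $\|B(u,v)\|_{-1}$. Up to signs, the
components of $\curl_hB(u,v)$ are
\[
\Div\partial_3(uv_i)-\partial_i(u\cdot\nabla v_3),\qquad i=1,2,
\]
so the other two terms control their $H^{-1}$-norms. This proves
\eqref{bilinear}. Finally, \eqref{a2} gives
$\|u\cdot\nabla u\|_{L^2}\le C|u|_{1/2}\|u\|_{3/2}$, and \eqref{app2} follows by
interpolation.
\end{proof}

\end{document}
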